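\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{deff}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Two-term asymptotics for fractal drums]
{Two-term Weyl asymptotics for fractal drums and the Ruelle operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a hyperbolic rational map whose Julia set $J$ has dimension $\delta>1$, and let $\Omega\subset\C$ be a bounded, completely invariant union of Fatou components. We prove that the number of Dirichlet eigenvalues of $\Omega$ not exceeding $k^2$ equals
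$\frac{|\Omega|}{4\pi}k^2-c_0\hH^\delta(J)k^\delta+O(k^{\delta-\epsilon})$ with $c_0>0$ and $\epsilon>0$. This is the form of expansion conjectured by Berry. It holds in particular for the Jordan domains bounded by the Julia sets of $z^2+c$, with $c\ne0$ in the main cardioid. We also obtain a two-term expansion, with remainder $o(k^\delta)$, for non-lattice self-similar snowflakes.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded open subset of $\R^2\simeq\C$. Denote by $0<\lambda_1\le\lambda_2\le\ldots$ the eigenvalues of the Dirichlet Laplacian $-\Delta_D$ in $\Omega$, and by $\varphi_j$ a corresponding real orthonormal basis of eigenfunctions. Set
$$N(k)=\#\{j:\ \lambda_j\le k^2\},\qquad D(k)=N(k)-\frac{|\Omega|}{4\pi}k^2,\qquad d(x)=\dist(x,\partial\Omega).$$
Weyl's law states that $D(k)=o(k^2)$. If $\partial\Omega$ is smooth and the periodic billiard trajectories have measure zero, then $D(k)=-\frac{|\partial\Omega|}{4\pi}k+o(k)$ by a theorem of Ivrii \cite{I}. For fractal boundaries Berry \cite{Be} proposed the following, now known as the Weyl--Berry conjecture.

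\medskip
\noindent
{\bf Conjecture}: {\it If $\partial\Omega$ has Hausdorff dimension $\delta\in(1,2)$, then $D(k)=-Ck^\delta+o(k^\delta)$, where $C>0$ is proportional to the Hausdorff measure $\hH^\delta(\partial\Omega)$.}
\medskip

In this generality the statement is false. Brossard and Carmona \cite{BC} showed that the relevant dimension is that of Minkowski. The modified conjecture of \cite{L1} holds for subsets of the line \cite{LP1} and fails in higher dimensions \cite{LP2}; for simply connected counterexamples see the recent preprint \cite{X}. What survives in general is an upper bound.

\begin{thm}[\cite{L1}]
If $1<\delta<2$ and $|\{x\in\Omega:\ d(x)\le r\}|=O(r^{2-\delta})$, then $D(k)=O(k^\delta)$.
\end{thm}

The open part of the problem concerns boundaries which reproduce themselves on all scales. Lapidus \cite{L2} conjectured that a two-term expansion holds for self-similar boundaries, with $C$ replaced by a periodic function of $\log k$ when the scaling ratios are powers of one number. He also proposed to extend this to nonlinear examples, such as Julia sets and limit sets of Kleinian groups.

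Two-term expansions have been obtained for sets assembled from disjoint rescaled copies of a simple shape, possibly joined through very small openings (see \cite{FV}, \cite{LV}). There the spectrum is, up to small errors, a union of rescaled spectra. For snowflakes the renewal theorem gives the asymptotics of the heat content (\cite{FLV}, \cite{LV}). Short time asymptotics of the heat equation do not determine $D(k)$, since this function is not monotone. The eigenvalues of snowflakes and of filled Julia sets were studied numerically in \cite{SW}. To our knowledge, the second term of $N(k)$ has not been established for any Jordan domain bounded by a fractal Julia set or by a snowflake curve.

Let $f$ be a rational map of degree at least $2$ with Julia set $J$. Recall that $f$ is {\it hyperbolic} if the orbit of each critical point converges to an attracting cycle. We consider open sets satisfying the condition
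$${\rm (F)}\qquad \Omega\subset\C\ \text{ is a non-empty bounded union of Fatou components, and }\ f^{-1}(\Omega)=\Omega .$$
Then $\partial\Omega=J$. The Hausdorff and Minkowski dimensions of $J$ have a common value $\delta<2$, and $0<\hH^\delta(J)<\infty$. Our main result is the following.

\begin{thm}
Let $f$ be hyperbolic, let $\Omega$ satisfy {\rm (F)}, and assume that $\delta>1$. Then there exist $c_0>0$ and $\epsilon>0$ such that
\begin{equation}\label{main}
N(k)=\frac{|\Omega|}{4\pi}k^2-c_0\,\hH^\delta(J)\,k^\delta+O(k^{\delta-\epsilon}),\qquad k\to\infty .
\end{equation}
Moreover, for every function $\chi$ on $\C$ with $\|\chi\|_{C^1}=\sup|\chi|+\sup|\nabla\chi|<\infty$ we have
\begin{equation}\label{local}
\sum_{\lambda_j\le k^2}\int_\Omega\chi\,\varphi_j^2\,dx=\frac{k^2}{4\pi}\int_\Omega\chi\,dx-c_0\,k^\delta\int_J\chi\,d\hH^\delta+O\big(\|\chi\|_{C^1}k^{\delta-\epsilon}\big).
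\end{equation}
\end{thm}

By \eqref{local}, the second term is distributed along the boundary according to the Hausdorff measure, as Berry expected. The constant $c_0$ is given by \eqref{cr} and \eqref{c0} below. It depends on $f$ and $\Omega$, and we do not claim that it is a function of $\delta$ alone. The exponent $\epsilon$ is not explicit. For polynomials with connected Julia set the assumption on $\delta$ excludes only the disc.

\begin{cor}
Let $f$ be a hyperbolic polynomial with connected Julia set, not affinely conjugate to a power of $z$, and let $\Omega$ be the interior of the filled Julia set. Then \eqref{main} and \eqref{local} hold. The spectral zeta function $\sum_j\lambda_j^{-s/2}$ has a meromorphic continuation to $\Re s>\delta-\epsilon$, whose only poles are simple ones at $s=2$ and $s=\delta$.
\end{cor}

For $f(z)=z^2+c$ with $c\ne0$ in the interior of the main cardioid of the Mandelbrot set, $\Omega$ is a Jordan domain.

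A simpler version of the argument applies to boundaries generated by similarities.

\begin{deff}
We call $\Omega$ a {\rm self-similar drum} if there are contracting similarities $S_1,\ldots,S_q$ with ratios $a_i$ and attractor $\Lambda$, similarities $\Sigma_1={\rm id},\Sigma_2,\ldots,\Sigma_m$, and a bounded open set $O$, such that:

{\rm (i)} the sets $S_i(O)$ are disjoint subsets of $O$, the sets $\Sigma_j(O)$ are disjoint, and $\partial\Omega=\bigcup_j\Sigma_j(\Lambda)$;

{\rm (ii)} $S(O\cap\Omega)=S(O)\cap\Omega$ whenever $S$ is one of the maps $S_i$, $\Sigma_j$;

{\rm (iii)} $O$ meets each of the sets $\Lambda$, $\Omega$ and $\C\setminus\overline\Omega$.

\noindent
Its dimension $\delta$ is determined by $\sum_i a_i^\delta=1$.
\end{deff}

For example, fix $1/3\le a<1/2$. On each side of an equilateral triangle replace the middle part, of relative length $1-2a$, by the two other sides of an outward equilateral triangle, and iterate. The resulting snowflake is a self-similar drum with ratios $a$, $1-2a$, $1-2a$, $a$ and with $1<\delta<2$. For $O$ one takes the open rhombus with acute angle $\pi/3$ whose long diagonal is a side of the initial triangle. The value $a=1/3$ gives the von Koch snowflake.

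\begin{thm}
Let $\Omega$ be a self-similar drum with $1<\delta<2$.

{\rm (a)} If the numbers $\log a_i$ generate a dense subgroup of $\R$, then $D(k)=-c_0k^\delta+o(k^\delta)$ with $c_0>0$.

{\rm (b)} If they generate $t_*\Z$, $t_*>0$, then there is a bounded $t_*$-periodic function $G$, positive on a set of positive measure, with the following property. For all $t$ outside a countable set, $k^{-\delta}D(k)\to-G(t)$ along the sequence $k=\exp(t+nt_*)$, $n\to\infty$.
\end{thm}

Part (a) proves the non-lattice case of the conjecture of Lapidus for these drums. Part (b) falls short of the lattice case: we do not remove the exceptional values of $t$, and we do not show that $G$ is everywhere positive or non-constant. Limit sets of Kleinian groups are not treated here.

The strategy for Theorem 2 comes from the work of Petkov and Stoyanov \cite{PS} on scattering by several convex obstacles. They build the resolvent from a series indexed by reflected rays, which does not converge absolutely in the region of interest. They compare its terms with the iterates of a Ruelle operator, sum it by means of Dolgopyat type estimates \cite{D}, and use a Phragm\'en--Lindel\"of argument to control the losses. In our problem the rays are replaced by the inverse branches of the iterates of $f$. The proof has three steps.

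First, in Sect. 3, we use the Dolgopyat type estimate of Oh and Winter \cite{OW} to continue the series $\sum_g|g'(z)|^s$, taken over all inverse branches, beyond its abscissa of absolute convergence $\Re s=\delta$. This counts the branches with a power saving. Such counting problems go back to Lalley \cite{La}, and the passage from Dolgopyat's estimates to error terms is due to Pollicott and Sharp \cite{PoS}.

Second, in Sect. 4, we compare the spectral function $e(x,k)=\sum_{\lambda_j\le k^2}\varphi_j(x)^2$ at the points $x$ and $g(x)$. The wave equation sees only a neighborhood of the point, and $g$ is nearly a similarity there. Because of the sharp cut-off in $k$, the comparison holds only up to a small dilation of the frequency.

Third, in Sect. 5, we write $D(k)$ as a series over the inverse branches. Points at a distance of many wavelengths from $J$ are handled by Seeley's interior estimate \cite{Se}, which suffices because $\delta>1$. For the remaining points we use the comparison. The scales $|g'(z)|$ are so evenly distributed that the dilation of the frequency has a negligible effect on the sum. This is how we avoid both a Tauberian theorem for $D(k)$ and any decoupling of $\Omega$ into pieces.

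Theorem 3 is proved in the Appendix, which uses only Sects. 2.2 and 4.

\section{Preliminaries}

The letters $c$ and $C$ stand for positive constants depending only on $\Omega$ and on the maps which define it. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. The open disc with center $z$ and radius $r$ is $B(z,r)$, and $\langle z\rangle=1+|z|$.

\subsection{Geometry of the Julia set}

Let $f$ and $\Omega$ be as in Theorem 2. Since $\Omega$ is open and completely invariant, Montel's theorem shows that it meets every neighborhood of every point of $J$. Hence $\partial\Omega=J$ and $J\subset\C$. The union $\Omega'$ of the remaining Fatou components contains $\infty$ and is completely invariant, so $\partial\Omega'=J$ as well.

We use the following standard consequences of hyperbolicity (see \cite{Su}, \cite{PU}). Every orbit in $\Omega$ converges to an attracting cycle. There are $r_0>0$ and $\alpha\in(0,1)$ such that for $z\in J$ and $n\ge0$ all $(\deg f)^n$ branches $g$ of $f^{-n}$ are univalent maps $B(z,r_0)\to\C$, and
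\begin{equation}\label{dist}
|g'(x)|\le C\alpha^n,\qquad \Big|\frac{g'(x)}{g'(x')}-1\Big|\le C|x-x'|,\qquad x,x'\in B(z,r_0).
\end{equation}
We denote by $\gG(z)$ the set of these branches for all $n\ge0$. The probability measure $\nu=\hH^\delta|_J/\hH^\delta(J)$ satisfies
\begin{equation}\label{reg}
\nu(B(z,r))\asymp r^\delta,\qquad z\in J,\ 0<r\le1 .
\end{equation}
By (F), we have $g(B\cap\Omega)=g(B)\cap\Omega$ for all $g\in\gG(z)$ and $B\subset B(z,r_0)$.

\begin{lem}
{\rm (a)} For $z\in J$ and $r\le1$, the disc $B(z,r)$ contains a disc of radius $cr$ lying in $\Omega$ and a disc of radius $cr$ disjoint from $\Omega$.

{\rm (b)} For $r\le1$ we have
\begin{equation}\label{area}
|\{x\in\Omega:\ d(x)\le r\}|\asymp r^{2-\delta},\qquad \int_{\{x\in\Omega:\ d(x)>r\}}\frac{dx}{d(x)}\lesssim r^{1-\delta}.
\end{equation}

{\rm (c)} If $z\in J$, $x\in\Omega\cap B(z,r_0/2)$ and $g\in\gG(z)$, then $d(g(x))\ge\frac14|g'(x)|\,d(x)$.
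\end{lem}

\begin{proof}
For $r$ bounded below, (a) follows from $\partial\Omega=\partial\Omega'=J$ by compactness. For small $r$, let $n$ be the first integer with $|(f^n)'(z)|\ge C_1/r$, where $C_1$ is a large constant. Then $|(f^n)'(z)|\asymp1/r$. Pull back two discs in $B(f^n(z),r_0)$ by the branch which sends $f^n(z)$ to $z$, and use \eqref{dist}.

By \eqref{reg}, a maximal $r$-separated subset of $J$ has $\asymp r^{-\delta}$ points. Together with (a) this gives the first estimate in (b). The second follows by dyadic summation, since $\delta>1$. Part (c) is Koebe's one-quarter theorem for the disc $B(x,d(x))$.
\end{proof}

\subsection{The spectral function}

In this subsection $\Omega$ is an arbitrary bounded open set. For $x\in\Omega$ put
$$e(x,k)=\sum_{\lambda_j\le k^2}\varphi_j(x)^2,\qquad R(x,k)=e(x,k)-\frac{k^2}{4\pi},$$
so that $D(k)=\int_\Omega R(x,k)\,dx$. Fix an even Schwartz function $\omega\ge0$ such that $\int\omega=1$, $\omega>0$ on $[-1,1]$ and $\supp\hat\omega\subset(-1,1)$. Set $\omega_T(\kappa)=T\omega(T\kappa)$. The next estimate is well known (\cite{Se}, \cite{Sa}); we recall the short proof.

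\begin{lem}
There is an absolute constant $C$ such that
\begin{equation}\label{seeley}
|R(x,k)|\le C\min\{k^2,\ k/d(x)\},\qquad x\in\Omega,\ k>0 .
\end{equation}
\end{lem}

\begin{proof}
The Dirichlet heat kernel satisfies $P(t,x,x)\le(4\pi t)^{-1}$. Taking $t=k^{-2}$ we get $e(x,k)\le Ck^2$. It remains to treat the case $kd\ge1$, where $d=d(x)$. Consider the even measures
$$\mu=\sum_j\varphi_j(x)^2\big(\delta_{\sqrt{\lambda_j}}+\delta_{-\sqrt{\lambda_j}}\big),\qquad \mu_0=\frac{|\kappa|}{2\pi}\,d\kappa .$$
By the finite speed of propagation for the wave equation, their Fourier transforms agree on $(-d,d)$. Hence $\mu*\omega_d=\mu_0*\omega_d\le C(|\kappa|+1/d)$. It follows that both measures give mass at most $C(|\kappa|+1/d)/d$ to the interval $[\kappa-1/d,\kappa+1/d]$.

The function $\one_{[-k,k]}*\omega_d$ has the same integral against $\mu$ and $\mu_0$. It differs from $\one_{[-k,k]}$ by at most $C\langle d(|\kappa|-k)\rangle^{-3}$. Therefore $2|R(x,k)|=|(\mu-\mu_0)([-k,k])|\le Ck/d$.
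\end{proof}

For $T\ge9$ introduce the smoothed spectral function
$$E_T(x,k)=\int_0^\infty F_T(\kappa/k)\,d_\kappa e(x,\kappa),\qquad F_T=\one_{[-1,1]}*\omega_T .$$
It is the value at $(x,x)$ of the continuous kernel of $F_T(\sqrt{-\Delta_D}/k)$, and $\supp\hat F_T\subset[-T,T]$. Set $\theta=T^{-1/2}$. The rapid decay of $\omega$ gives, for $\kappa\ge0$,
$$\one_{[0,1-\theta]}(\kappa)-CT^{-1}\langle\kappa\rangle^{-3}\le F_T(\kappa)\le\one_{[0,1+\theta]}(\kappa)+CT^{-1}\langle\kappa\rangle^{-3}.$$
Since $e(x,\kappa)\le C\kappa^2$, we obtain
\begin{equation}\label{smooth}
e(x,(1-\theta)k)-Ck^2/T\le E_T(x,k)\le e(x,(1+\theta)k)+Ck^2/T .
\end{equation}

The sign of the second term will come from the following lemma, in the spirit of \cite{BC}.

\begin{lem}
Assume that for every small $t>0$ there is a set $X_t\subset\Omega$ with $|X_t|\ge ct^{1-\delta/2}$, each point of which lies within $C\sqrt t$ of a disc of radius $c\sqrt t$ disjoint from $\Omega$. Then for some $c'>0$ and all small $t$,
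\begin{equation}\label{heat}
\int_0^\infty D(k)\,2tk\exp(-tk^2)\,dk\le-c't^{-\delta/2}.
\end{equation}
In particular, if $k^{-\delta}D(k)$ has a finite limit as $k\to\infty$, this limit is negative.
\end{lem}

\begin{proof}
The left hand side of \eqref{heat} equals $\int_\Omega\big(P(t,x,x)-(4\pi t)^{-1}\big)dx$, and the integrand is non-positive. The quantity $4\pi tP(t,x,x)$ is the probability that a Brownian bridge from $x$ to $x$ stays in $\Omega$ during time $t$. By scaling, for $x\in X_t$ the bridge enters the given disc with probability bounded below. Hence the integrand is at most $-c/t$ on $X_t$, with a new $c>0$.
\end{proof}

\section{Ruelle operator and inverse branches}

Denote by $\Lip(J)$ the Banach space of Lipschitz functions on $J$. For $s\in\C$ the {\it Ruelle operator} is defined by
$$L_sw(z)=\sum_{f(y)=z}|f'(y)|^{-s}w(y),\qquad z\in J .$$
We recall the Ruelle--Perron--Frobenius theorem and Bowen's formula in this setting (see \cite{PU}, \cite{PP}). On $\Lip(J)$ the operator $L_\delta$ has the simple eigenvalue $1$, and the rest of its spectrum lies in a smaller disc. We have $L_\delta^*\nu=\nu$, and there is an eigenfunction $h>0$ with $\int h\,d\nu=1$. For $s$ close to $\delta$ the leading eigenvalue of $L_s$ is analytic in $s$, and its derivative at $\delta$ equals $-\ell$, where
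$$\ell=\int_J\log|f'|\,h\,d\nu>0 .$$
The powers $L_\delta^n$ are uniformly bounded on $C(J)$. Together with \eqref{dist} this gives, for $t\in\R$,
\begin{equation}\label{LY}
\|L_{\delta+\ii t}^nw\|_\infty\lesssim\|w\|_\infty,\qquad
\Lip(L_{\delta+\ii t}^nw)\lesssim\langle t\rangle\|w\|_\infty+\alpha^n\Lip(w).
\end{equation}
By Hennion's theorem \cite{He}, $L_{\delta+\ii t}$ has essential spectral radius less than $1$ on $\Lip(J)$.

We need the Dolgopyat type estimate of Oh and Winter. They prove it for operators twisted also by the characters of the circle. We use only the trivial character, and only the following weak form of their result.

\begin{thm}[{\cite[Theorem 2.7]{OW}}]
Let $f$ be a hyperbolic rational map whose Julia set $J\subset\C$ is not contained in a circle or a line. Then there are $t_0\ge1$, $C>0$ and $\gamma\in(0,1)$ such that for all $|t|\ge t_0$, $n\ge0$ and all $w$ with $\|w\|_{C^1}<\infty$,
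$$\|L_{\delta+\ii t}^nw\|_{L^2(\nu)}\le C|t|^2\gamma^n\|w\|_{C^1}.$$
\end{thm}

The hypothesis holds in our case, because $\delta>1$. For $z\in J$ and $X>0$ set
$$\nN_\chi(z,X)=\sum_{g\in\gG(z),\ |g'(z)|\ge1/X}\chi(g(z)).$$

\begin{prop}
There is $\epsilon_0\in(0,1)$ such that for all $\chi\ge0$ with $\|\chi\|_{C^1}\le1$, all $z\in J$ and all $X\ge1$,
\begin{equation}\label{count}
\Big|\nN_\chi(z,X)-\frac{h(z)\,\nu(\chi)}{\delta\ell}X^\delta\Big|\lesssim X^{\delta-\epsilon_0},\qquad \nu(\chi)=\int_J\chi\,d\nu .
\end{equation}
\end{prop}

\begin{proof}
Consider the series
$$Z(s)=\sum_{g\in\gG(z)}|g'(z)|^s\chi(g(z))=\sum_{n=0}^\infty L_s^n\chi(z),$$
which converges absolutely for $\Re s>\delta$. All bounds below are uniform in $z$ and $\chi$.

{\it Large $|\Im s|$.} Let $u\in\Lip(J)$ satisfy $\|u\|_\infty+\Lip(u)\le M$. Then $|u|\ge\|u\|_\infty/2$ on a ball in $J$ of radius $\|u\|_\infty/(2M)$, so \eqref{reg} gives $\|u\|_\infty^{2+\delta}\lesssim M^\delta\|u\|_{L^2(\nu)}^2$. Combining this with \eqref{LY} and Theorem 4, we get
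\begin{equation}\label{dolg}
\|L_{\delta+\ii t}^nw\|_\infty\lesssim|t|^2\gamma^{n/2}\|w\|_{C^1},\qquad|t|\ge t_0 .
\end{equation}
Let $|t|\ge t_0+1$. The entire function $s\mapsto L_s^n\chi(z)$ is bounded by $\exp(Cn)$ on the disc $|s-\delta-\ii t|\le1$, and it satisfies \eqref{dolg} on the vertical diameter. Apply the two constants theorem in each half disc. At the point $\sigma+\ii t$ the harmonic measure of the circular arc is $O(|\sigma-\delta|)$. Hence for some small $\epsilon_1\in(0,1/2)$,
$$|L_{\sigma+\ii t}^n\chi(z)|\lesssim|t|^2\gamma^{n/4},\qquad|\sigma-\delta|\le\epsilon_1 .$$
Thus $Z(s)$ is analytic and $O(|\Im s|^2)$ for $\delta-\epsilon_1\le\Re s\le3$, $|\Im s|\ge t_0+1$.

{\it Bounded $|\Im s|$.} We claim that $L_{\delta+\ii t}$ has spectral radius less than $1$ on $\Lip(J)$ for every $t\ne0$. Otherwise $L_{\delta+\ii t}w=\zeta w$ with $w\ne0$ and $|\zeta|=1$. Then $|w|\le L_\delta|w|$. Both sides have the same integral against $\nu$, so they are equal, and $|w|$ is a multiple of $h$. Equality in the triangle inequality shows that $v=w/|w|$ satisfies $|f'|^{-\ii t}v=\zeta\,v\circ f$. Therefore
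$$L_{\delta+\ii mt}(v^mh)=\zeta^mv^mh,\qquad m\in\Z .$$
On the other hand, for $|mt|\ge t_0$ the estimates \eqref{LY} and \eqref{dolg}, with the density of $C^1$ functions in $C(J)$, give $L_{\delta+\ii mt}^nu\to0$ for every $u\in C(J)$. This contradiction proves the claim.

After decreasing $\epsilon_1$, analytic perturbation theory and compactness show that $Z(s)=((I-L_s)^{-1}\chi)(z)$ is meromorphic for $\Re s\ge\delta-\epsilon_1$, $|\Im s|\le t_0+1$. Its only pole is a simple one at $s=\delta$, with residue $h(z)\nu(\chi)/\ell$.

{\it Conclusion.} For $0<\eta\le1/2$ choose functions $\psi_\pm\in C^\infty([0,\infty))$ with $|\psi_\pm^{(4)}|\lesssim\eta^{-4}$ and
$$\one_{[0,1-\eta]}\le\psi_-\le\one_{[0,1]}\le\psi_+\le\one_{[0,1+\eta]} .$$
Their Mellin transforms satisfy $\tilde\psi_\pm(\delta)=1/\delta+O(\eta)$, and $|\tilde\psi_\pm(s)|\lesssim\eta^{-3}|s|^{-4}$ for $1/2\le\Re s\le3$. Since $\chi\ge0$, the number $\nN_\chi(z,X)$ lies between the two sums
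$$\sum_g\chi(g(z))\,\psi_\pm\Big(\frac1{X|g'(z)|}\Big)=\frac1{2\pi\ii}\int_{\Re s=3}\tilde\psi_\pm(s)X^sZ(s)\,ds .$$
Moving the line of integration to $\Re s=\delta-\epsilon_1$, we see that both equal the main term in \eqref{count} up to $O(\eta X^\delta+\eta^{-3}X^{\delta-\epsilon_1})$. Take $\eta=\frac12X^{-\epsilon_1/4}$ and $\epsilon_0=\epsilon_1/4$.
\end{proof}

The derivatives $|g'(z)|$ are uniformly bounded, so \eqref{count} with $\chi=1$ implies
\begin{equation}\label{upper}
\#\{g\in\gG(z):\ |g'(z)|\ge1/X\}\lesssim X^\delta\qquad\text{for all }X>0 .
\end{equation}

\section{Estimates for the spectral function under conformal maps}

In this section $\Omega\subset\C$ is an arbitrary bounded open set, and all constants are absolute.

\begin{prop}
Let $x\in\Omega$ and $B=B(x,\rho)$. Let $g$ be univalent on $B$, with $g(B\cap\Omega)=g(B)\cap\Omega$, and set $a=|g'(x)|$. Let $T\ge9$ and $\theta=T^{-1/2}$, and assume that
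$$\big|a^{-2}|g'|^2-1\big|\le T^{-9}\quad\text{on }B .$$
Then for all $k\ge8T/\rho$,
\begin{equation}\label{comp}
e(x,(1-3\theta)k)-Ck^2/T\le a^2e(g(x),k/a)\le e(x,(1+3\theta)k)+Ck^2/T .
\end{equation}
\end{prop}

\begin{proof}
We will show that
\begin{equation}\label{compE}
|a^2E_T(g(x),k/a)-E_T(x,k)|\le Ck^2/T,\qquad k\ge4T/\rho .
\end{equation}
To deduce \eqref{comp}, use \eqref{compE} at the frequencies $k/(1\mp\theta)$ and apply \eqref{smooth} at the points $x$ and $g(x)$.

Set $p=a^{-2}|g'|^2$ on $B$ and $p=1$ elsewhere. Let $H_p=-p^{-1}\Delta_D$ be the self-adjoint operator on $L^2(\Omega,p\,dy)$ defined by the form $\int|\nabla u|^2dy$ on $H_0^1(\Omega)$. Thus $H_1=-\Delta_D$.

{\it Step 1. Transport by $g$.} Let $u_0\in C_0^\infty(\Omega\cap B(x,\rho/4))$ and $u(t)=\cos(t\sqrt{H_p})u_0$. Since $p\ge1/4$, the energy method shows that $u$ propagates with speed at most $2$; no regularity of $\partial\Omega$ is needed for this. Hence $u(t)$ is supported in the closure of $B(x,3\rho/4)$ for $|t|\le\rho/4$.

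For these $t$ the function $v(t)=u(t)\circ g^{-1}$, extended by zero, belongs to $H_0^1(\Omega)$. The Dirichlet integral is conformally invariant, and the Jacobian of $g$ is $a^2p$. So $v$ is a finite energy solution of $\partial_t^2v=a^2\Delta v$. By uniqueness, $v(t)=\cos(ta\sqrt{-\Delta_D})v(0)$.

Now use the formula
$$F_T(\sqrt H/k)=\frac1{2\pi}\int_{-T}^T\hat F_T(t)\cos(t\sqrt H/k)\,dt,$$
and note that $T/k\le\rho/4$. Let $K(y,y')$ be the kernel of $F_T(a\sqrt{-\Delta_D}/k)$. We conclude that near $(x,x)$ the operator $F_T(\sqrt{H_p}/k)\,p^{-1}$ has the continuous kernel $a^2K(g(y),g(y'))$ with respect to Lebesgue measure. The value of this kernel at $(x,x)$ is $a^2E_T(g(x),k/a)$.

{\it Step 2. Removal of the weight.} It remains to prove that
\begin{equation}\label{L1}
\big\|F_T(\sqrt{H_p}/k)\,p^{-1}-F_T(\sqrt{H_1}/k)\big\|_{L^1\to L^\infty}\le Ck^2/T .
\end{equation}
After a dilation of $\Omega$ we may assume that $k=1$. For non-real $z$, and for $z=-1$, put
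$$G_p(z)=(-\Delta_D-zp)^{-1}=(H_p-z)^{-1}p^{-1}.$$
Since $p\ge1/2$, the maximum principle shows that the kernel of $G_p(-1)$ is non-negative and bounded by that of $(-\Delta+1/2)^{-1}$ in $\R^2$. The latter is a convolution with an $L^2$ function, so $\|G_p(-1)\|_{L^2\to L^\infty}\le C$. We also have $\|(H_p+1)(H_p-z)^{-1}\|\le C\langle z\rangle/|\Im z|$. Using duality for the second norm, we get
$$\|G_p(z)\|_{L^2\to L^\infty}+\|G_1(z)\|_{L^1\to L^2}\le C\langle z\rangle/|\Im z| .$$
The identity $G_p(z)-G_1(z)=zG_p(z)(p-1)G_1(z)$ now gives
\begin{equation}\label{res}
\|G_p(z)-G_1(z)\|_{L^1\to L^\infty}\le CT^{-9}\langle z\rangle^3|\Im z|^{-2}.
\end{equation}

The function $F_T$ is even, and $|F_T^{(j)}(\kappa)|\le C_jT^j\langle\kappa\rangle^{-20}$ for all $j$. Hence $\Phi(\lambda)=F_T(\sqrt\lambda)$ extends to a $C^4$ function on $\R$ with $|\Phi^{(j)}(\lambda)|\le CT^8\langle\lambda\rangle^{-10}$ for $j\le4$. Its standard almost analytic extension $\tilde\Phi$ of order $3$ satisfies $|\bar\partial\tilde\Phi(z)|\le CT^8|\Im z|^3\langle z\rangle^{-10}$. By the Helffer--Sj\"ostrand formula (see \cite[Sect. 2.2]{Da}),
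$$\Phi(H_p)\,p^{-1}-\Phi(H_1)=\frac1\pi\int_\C\bar\partial\tilde\Phi(z)\big(G_p(z)-G_1(z)\big)\,d\Re z\,d\Im z .$$
Together with \eqref{res} this proves \eqref{L1}. Both kernels are continuous near $(x,x)$, so \eqref{compE} follows.
\end{proof}

\noindent
{\bf Remark 1.} If $g$ is a similarity of ratio $a$, preserving the orientation or not, then Step 1 applies with $p=1$. It gives $a^2E_T(g(x),k/a)=E_T(x,k)$ for $k\ge4T/\rho$.

\section{The second term}

We return to the assumptions of Theorem 2. For small $r>0$ introduce the layer
$$A_r=\{x\in\Omega:\ d(x)\le r,\ \ d(f^n(x))>r\ \text{ for all }n\ge1\}.$$
Since $f$ is Lipschitz near $J$, we have $d(x)\asymp r$ on $A_r$, and \eqref{area} gives $|A_r|\lesssim r^{2-\delta}$. A point $y\in\Omega$ belongs to $f^{-n}(A_r)$ precisely when $n$ is the last time at which $d(f^n(y))\le r$. Every orbit in $\Omega$ tends to an attracting cycle. Hence, for small $r$, the sets $f^{-n}(A_r)$, $n\ge0$, are disjoint, and their union $V_r$ contains $\{y\in\Omega:\ d(y)\le r\}$.

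For $x\in A_r$ choose, in a measurable way, a nearest point $z(x)\in J$. Set
\begin{equation}\label{cr}
W(x)=-\delta\int_0^\infty R(x,\kappa)\,\kappa^{-\delta-1}d\kappa,\qquad
c(r)=\frac1{\delta\ell}\int_{A_r}h(z(x))\,W(x)\,dx .
\end{equation}
By \eqref{seeley} and the inequalities $1<\delta<2$, the first integral converges absolutely and $|W(x)|\lesssim d(x)^{\delta-2}$.

\begin{prop}
There is $\epsilon_2>0$ such that for all small $r>0$, all $k\ge r^{-2}$ and all $\chi\ge0$ with $\|\chi\|_{C^1}\le1$,
\begin{equation}\label{key}
\Big|k^{-\delta}\int_\Omega\chi(y)R(y,k)\,dy+c(r)\,\nu(\chi)\Big|\lesssim r^{\epsilon_2}.
\end{equation}
\end{prop}

\begin{proof}
Choose the parameters
$$T=r^{-1/12},\qquad\theta=T^{-1/2}=r^{-1/24},\qquad K=r^{-\beta},\qquad\beta=\min\{1/48,\ \epsilon_0/8\}.$$
Note that $kr\ge r^{-1}\ge K$. By \eqref{seeley} and \eqref{area},
\begin{equation}\label{interior}
\int_{\Omega\setminus V_r}|R(y,k)|\,dy\lesssim kr^{1-\delta}\le k^\delta r^{\delta-1}.
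\end{equation}
The preimages of a point $x\in A_r$ under the iterates of $f$ are the points $g(x)$, $g\in\gG(z(x))$. A change of variables gives
\begin{equation}\label{series}
\int_{V_r}\chi(y)R(y,k)\,dy=\int_{A_r}S(x)\,dx,\qquad
S(x)=\sum_{g\in\gG(z(x))}\chi(g(x))\,|g'(x)|^2R(g(x),k).
\end{equation}
Fix $x\in A_r$, write $z=z(x)$, and put
$$\tau_g=kr|g'(z)|,\qquad Y=r^{-2}(kr)^\delta .$$
Up to a bounded factor, $\tau_g$ is the distance from $g(x)$ to $J$ measured in wavelengths. We have $|A_r|\,Y\lesssim k^\delta$, so errors in $S(x)$ are to be compared with $Y$.

{\it Step 1. Very large and very small $\tau_g$.} By \eqref{dist}, $|g'(x)|=|g'(z)|(1+O(r))$. Lemma 1(c), \eqref{seeley} and \eqref{upper} give
$$|g'(x)|^2|R(g(x),k)|\lesssim r^{-2}\min\{\tau_g^2,\tau_g\},\qquad
\#\{g:\ \tau_g\ge\tau\}\lesssim(kr/\tau)^\delta .$$
Sum over dyadic ranges of $\tau_g$. The series defining $S(x)$ is absolutely bounded by $CY$, and the terms with $\tau_g\notin[K^{-1},K)$ contribute $O\big(Y(K^{1-\delta}+K^{\delta-2})\big)$. Replacing $\chi(g(x))$ by $\chi(g(z))$ produces an error $O(Yr)$. We also record that
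\begin{equation}\label{squares}
\sum_{\tau_g<K}r^{-2}\tau_g^2\lesssim YK^{2-\delta}\le YK .
\end{equation}

{\it Step 2. Comparison of the remaining terms.} Let $K^{-1}\le\tau_g<K$. We apply Proposition 2 with $\rho=16TKr$ and with the frequency $k|g'(x)|$ in place of $k$. Its assumptions hold for small $r$. Indeed, $B(x,\rho)\subset B(z,r_0)$, and the distortion of $g$ on $B(x,\rho)$ is $O(\rho)$ by \eqref{dist}. Moreover $T^9\rho=16r^{1/6-\beta}\to0$ and $k|g'(x)|\ge(2Kr)^{-1}=8T/\rho$.

Since $k|g'(x)|=(1+O(r))\tau_g/r$ and $r=o(\theta)$, the monotonicity of $e(x,\cdot)$ and \eqref{comp} give
$$R\Big(x,(1-4\theta)\frac{\tau_g}r\Big)-C\theta\frac{\tau_g^2}{r^2}\le|g'(x)|^2R(g(x),k)\le R\Big(x,(1+4\theta)\frac{\tau_g}r\Big)+C\theta\frac{\tau_g^2}{r^2}.$$
Multiply by $\chi(g(z))\ge0$, sum, and use \eqref{squares} and Step 1. We obtain
\begin{equation}\label{sandwich}
S_--CY\eta\le S(x)\le S_++CY\eta,\qquad\eta=K^{1-\delta}+K^{\delta-2}+\theta K,
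\end{equation}
where
$$S_\pm=\sum_{K^{-1}\le\tau_g<K}\chi(g(z))\,R_\pm(\tau_g),\qquad R_\pm(\tau)=R\big(x,(1\pm4\theta)\tau/r\big).$$

{\it Step 3. Summation over the branches.} The sums $S_\pm$ involve the spectral function at the single point $x$. For $K^{-1}\le\tau\le K$, Proposition 1 gives
$$\sum_{\tau_g\ge\tau}\chi(g(z))=\nN_\chi(z,kr/\tau)=b\,(kr/\tau)^\delta+O\big((krK)^{\delta-\epsilon_0}\big),\qquad b=\frac{h(z)\nu(\chi)}{\delta\ell}.$$
Each of $R_\pm$ is a difference of two non-decreasing functions with values in $[0,CK^2r^{-2}]$ on $[0,K]$. So its supremum and its total variation there are $O(K^2r^{-2})$. Integration by parts in the Stieltjes integral yields
$$S_\pm=b\,(kr)^\delta\,\delta\int_{1/K}^KR_\pm(\tau)\,\tau^{-\delta-1}d\tau+O\big(YK^4(kr)^{-\epsilon_0}\big).$$
By \eqref{seeley}, $|R_\pm(\tau)|\lesssim r^{-2}\min\{\tau^2,\tau\}$. Hence the integral may be extended to $(0,\infty)$ at the cost of an error $O(Y\eta)$ in $S_\pm$. The substitution $\kappa=(1\pm4\theta)\tau/r$ then shows that the dilation only produces a constant factor:
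$$S_\pm=-(1\pm4\theta)^\delta\,b\,k^\delta W(x)+O\big(Y\eta+YK^4(kr)^{-\epsilon_0}\big).$$
Since $k^\delta|W(x)|\lesssim Y$, this factor may be replaced by $1$.

By the choice of the parameters, $\theta K\le r^{1/48}$ and $K^4(kr)^{-\epsilon_0}\le r^{\epsilon_0/2}$. Thus \eqref{sandwich} gives
$$S(x)=-\frac{h(z(x))\,\nu(\chi)}{\delta\ell}\,W(x)\,k^\delta+O(Yr^{\epsilon_2}),\qquad\epsilon_2=\beta\min\{\delta-1,\ 2-\delta\},$$
uniformly for $x\in A_r$. Integrating over $A_r$ and using \eqref{interior} and \eqref{series}, we get \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $r'<r$. Apply \eqref{key} with $\chi=1$ to both $r$ and $r'$, at the same frequency $k=(r')^{-2}$. This gives $|c(r)-c(r')|\lesssim r^{\epsilon_2}$. Therefore the limit
\begin{equation}\label{c0}
c_0=\frac1{\hH^\delta(J)}\lim_{r\to0}c(r)
\end{equation}
exists, and $c(r)=c_0\hH^\delta(J)+O(r^{\epsilon_2})$. Taking $r=k^{-1/2}$ in \eqref{key}, we obtain \eqref{local} for $\chi\ge0$, with $\epsilon=\epsilon_2/2$. The general case follows by linearity, and $\chi=1$ gives \eqref{main}.

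By Lemma 1, the sets $X_t=\{x\in\Omega:\ d(x)\le\sqrt t\}$ satisfy the assumption of Lemma 3. Hence $c_0>0$.
\end{proof}

\begin{proof}[Proof of Corollary 1]
Since $J$ is connected, the finite critical points have bounded orbits. By hyperbolicity these converge to finite attracting cycles. So $\Omega$ is non-empty and satisfies (F). By a theorem of Zdunik \cite{Z}, a connected polynomial Julia set has dimension greater than $1$, unless the polynomial is conjugate to a power of $z$ or, up to sign, to a Chebyshev polynomial. The latter are not hyperbolic. Thus Theorem 2 applies. The last assertion follows by inserting \eqref{main} in the formula $\sum_j\lambda_j^{-s/2}=s\int_{\sqrt{\lambda_1}}^\infty N(k)k^{-s-1}dk$, valid for $\Re s>2$.
\end{proof}

\noindent
{\bf Remark 2.} In terms of the heat kernel,
$$W(x)=\frac1{\Gamma(\delta/2)}\int_0^\infty t^{\delta/2-1}\Big(\frac1{4\pi t}-P(t,x,x)\Big)dt .$$
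So $c_0$ is an average, over the Julia set, of the difference between the kernels of $(-\Delta)^{-\delta/2}$ in the plane and in $\Omega$.

\section{Appendix: Self-similar drums}

Here we prove Theorem 3. The renewal theorem replaces Sect. 3, and it is applied as in the study of the Minkowski content in \cite{Ga}.

For a word $w=i_1\ldots i_n$ put $S_w=S_{i_1}\circ\cdots\circ S_{i_n}$ and $a_w=a_{i_1}\cdots a_{i_n}$. Let $\mathcal W_\rho$ be the set of words $w$ with $a_w\le\rho$ all of whose proper prefixes have ratio greater than $\rho$. Then $a_w\asymp\rho$ on $\mathcal W_\rho$ and $\sum_{w\in\mathcal W_\rho}a_w^\delta=1$, so $\#\mathcal W_\rho\asymp\rho^{-\delta}$. The sets $S_w(\Lambda)$, $w\in\mathcal W_\rho$, cover $\Lambda$. Hence the upper bounds in \eqref{area} hold, and \eqref{seeley} gives $|D(k)|\lesssim k^\delta$ for all $k>0$.

By (iii), $O$ contains a disc $B_1\subset\Omega$ and a disc $B_2$ disjoint from $\Omega$. The sets $S_w(O)$, $w\in\mathcal W_\rho$, are disjoint, and by (ii) we have $S_w(B_1)\subset\Omega$ and $S_w(B_2)\cap\Omega=\emptyset$. So Lemma 3 applies with $X_t=\bigcup S_w(B_1)$, the union being taken over $w\in\mathcal W_{\sqrt t}$.

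Let $\mathcal S=\{S_1,\ldots,S_q,\Sigma_2,\ldots,\Sigma_m\}$. The sets $S(O)$, $S\in\mathcal S$, are disjoint, and $\partial\Omega=\bigcup_{S\in\mathcal S}S(\Lambda)$.

\begin{lem}
There is $\epsilon>0$ such that, for $\rho\le1$, all points $x$ with $d(x)\le\rho$ outside a set of area $O(\rho^{2-\delta+\epsilon})$ satisfy $B(x,\rho)\subset S(O)$ for some $S\in\mathcal S$.
\end{lem}

\begin{proof}
It is enough to estimate, for small $\rho$, the area of the set of $x$ with $\dist(x,\Lambda)\le\rho$ and $B(x,\rho)\not\subset O$. Such a point lies within $\rho$ of $S_w(\Lambda)$ for some $w\in\mathcal W_\rho$.

Since $O$ meets $\Lambda$, there is a word $u$ such that $S_u(\Lambda)$ is at a distance $c_u>0$ from $\C\setminus O$. If $w=vuv'$ with $c_ua_v>2\rho$, then $S_w(\Lambda)$ is at a distance greater than $2\rho$ from the complement of $S_v(O)\subset O$. This would give $B(x,\rho)\subset O$. Consequently $u$ does not occur among the first $c\log(1/\rho)$ letters of $w$.

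For the Bernoulli measure with weights $a_i^\delta$ this event has probability $O(\rho^\epsilon)$, while each $w\in\mathcal W_\rho$ has probability $\asymp\rho^\delta$. So there are $O(\rho^{\epsilon-\delta})$ such words, and each accounts for an area $O(\rho^2)$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Fix $\theta\in(0,1/3]$, and put $T=\theta^{-2}$ and $K=\theta^{-1}$. Choose a continuous function $\psi$ with $\one_{[0,K]}\le\psi\le\one_{[0,2K]}$ on $[0,\infty)$, and set
$$J_\theta(x,k)=\psi(kd(x))\Big(E_T(x,k)-\frac{k^2}{4\pi}\Big),\qquad Q(k)=\int_\Omega J_\theta(x,k)\,dx .$$
Let $k_\pm=k/(1\mp\theta)$. By \eqref{smooth},
$$E_T(x,k_-)-\frac{k_-^2}{4\pi}-C\theta k^2\le R(x,k)\le E_T(x,k_+)-\frac{k_+^2}{4\pi}+C\theta k^2 .$$
Multiply the two inequalities by $\psi(k_\mp d(x))$ respectively and integrate. The error is $O(\theta K^{2-\delta}k^\delta)$. By \eqref{seeley} and \eqref{area}, the integrals of $(1-\psi(k_\pm d(x)))|R(x,k)|$ are $O(K^{1-\delta}k^\delta)$. Hence for large $k$,
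\begin{equation}\label{QD}
Q(k_-)-C\theta^{\delta-1}k^\delta\le D(k)\le Q(k_+)+C\theta^{\delta-1}k^\delta,
\end{equation}
with $C$ independent of $\theta$. In particular $\limsup k^{-\delta}|Q(k)|$ is bounded independently of $\theta$.

Next we find the asymptotics of $Q$, allowing the implied constants to depend on $\theta$. Let $\rho=(2K+4T)/k$. Denote by $Q_0(k)$ the integral of $J_\theta(x,k)$ over the points $x\in\Omega$ with $B(x,\rho)\subset O$. This function is continuous and vanishes for small $k$.

Let $S\in\mathcal S$ have ratio $a_S$. By (ii) and Remark 1, the integral of $J_\theta(x,k)$ over the points $x\in\Omega$ with $B(x,\rho)\subset S(O)$ equals $Q_0(a_Sk)$. The function $J_\theta(\cdot,k)$ is $O(k^2)$ and is supported where $d(x)\le\rho$. So Lemma 4 gives
$$Q(k)=\sum_{S\in\mathcal S}Q_0(a_Sk)+O(k^{\delta-\epsilon}),\qquad
Q_0(k)=\sum_{i=1}^qQ_0(a_ik)+O(k^{\delta-\epsilon}).$$
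The second relation says that $U(t)=\exp(-\delta t)Q_0(\exp t)$ satisfies the renewal equation
$$U(t)=\sum_{i=1}^qa_i^\delta\,U(t+\log a_i)+u(t).$$
Here $u$ is continuous and decays exponentially at $+\infty$, and both $U$ and $u$ vanish near $-\infty$. By the renewal theorem \cite[Ch. XI]{Fe}, $U(t)$ has a limit as $t\to\infty$ in case (a), and $U(t+nt_*)$ has a limit for every $t$ in case (b). The first relation shows that $k^{-\delta}Q(k)$ has the same property, with $k=\exp t$.

In case (a), \eqref{QD} shows that the upper and lower limits of $k^{-\delta}D(k)$ differ by $O(\theta^{\delta-1})$. Since $\theta$ is arbitrary, the limit exists. It is negative by Lemma 3.

In case (b), let $\overline D(t)$ and $\underline D(t)$ be the upper and lower limits of $k^{-\delta}D(k)$ along $k=\exp(t+nt_*)$. They are bounded and $t_*$-periodic. For $t'=t+\log\frac{1+\theta}{1-\theta}$, the upper bound in \eqref{QD} at $t$ and the lower bound at $t'$ involve the same values of $Q$. Hence $\overline D(t)\le\underline D(t')+C\theta^{\delta-1}$, and so
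$$\overline D(t)\le\liminf_{t'\searrow t}\underline D(t').$$
For any real function $\phi$, the set of $t$ with $\phi(t)<\liminf_{t'\searrow t}\phi(t')$ is countable. Indeed, for fixed rationals $y$ and $\eta>0$, the points $t$ with $\phi(t)<y$ and $\phi>y$ on $(t,t+\eta)$ are $\eta$-separated. Therefore $\overline D=\underline D$ outside a countable set, and we put $G=-\overline D$.

Finally, apply \eqref{heat} with $t=\exp(-2nt_*)$ and let $n\to\infty$. By dominated convergence,
$$\int_0^\infty G(\log\kappa)\,\kappa^{1+\delta}\exp(-\kappa^2)\,d\kappa>0 .$$
Thus $G>0$ on a set of positive measure.
\end{proof}

\end{document}
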